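\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Wound groups and Hilbert's tenth problem]{Wound unipotent groups and Hilbert's tenth problem for $\FF_q((t))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a large field of characteristic $p$ and finite degree of imperfection is existentially closed in every extension that has a rational place. We deduce that there is an algorithm which decides whether a system of polynomial equations over $\FF_q(t)$ has a solution in $\FF_q((t))$. Both statements were known to follow from local uniformization. Our proof uses no desingularization and is based on torsors under wound unipotent groups.
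\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a field of characteristic $p>0$ which is large in the sense of Pop~\cite{pop}, that is, existentially closed in $K((t))$. Let $L$ be the function field of a proper $K$-variety $X$, and suppose that $L$ has a $K$-rational place. The center of the place is a rational point of $X$ which may be singular. One asks whether $X$ also has a smooth rational point or, equivalently, whether $K$ is existentially closed in $L$. Kuhlmann~\cite[Thm.~17]{k04} proved this for perfect $K$. The general statement is hypothesis (R4) of Anscombe-Dittmann-Fehm~\cite{adf} and Open Problem~14 of~\cite{k25}. It follows from local uniformization, and so it holds in dimension at most three by Cossart-Piltant~\cite{cp}. Knaf-Kuhlmann~\cite{kk} recently showed that it holds after a finite purely inseparable extension of $K$.

The proof for perfect $K$ adjoins one transcendental element at a time. In the imperfect case this meets the obstacle that a henselian defectless field need not be existentially closed in its maximal immediate extensions~\cite{k01}. We measure the failure by a torsor under a wound unipotent group, which in general is not commutative. These groups are reviewed in Sect.~\ref{wound}, and their torsors are studied in Sects.~\ref{tight} and~\ref{discs}. In Sect.~\ref{translations} we filter a saturated valued field by subfields, each of which carries an action of a system of formal groups. In Sect.~\ref{descent} we carry a torsor down this filtration. If the torsor varies under the action, then its group can be replaced by a proper quotient, and if it does not, then we can pass to the preceding subfield. An induction on the transcendence degree in Sect.~\ref{places} then gives the following result.

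\begin{bigthm}\label{main}
Let $K$ be a large field of characteristic $p>0$ with $[K:K^p]<\infty$, and let $L$ be an extension of $K$ with a valuation that is trivial on $K$. If $K$ is existentially closed in the residue field, then $K$ is existentially closed in $L$.
\end{bigthm}

Thus (R4) holds for fields of finite degree of imperfection, with no condition on $p$ or on the dimension. The finiteness of $[K:K^p]$ is used throughout, and we do not settle the case where it fails.

The case we treat suffices for Hilbert's tenth problem over $\FF((t))$, where $\FF$ is a finite field. Denef-Schoutens~\cite{ds} gave an algorithm for equations with coefficients in $\FF(t)$ under the assumption of resolution of singularities, and the assumption was weakened to (R4) in~\cite{adf}. Unconditionally, Anscombe-Fehm decided the existential sentences that do not involve $t$~\cite{af16}, and those in the language of rings with $t$ that have at most four quantifiers~\cite{af26}. Combining Thm.~\ref{main} with the argument of~\cite{adf}, we remove these restrictions.

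\begin{bigthm}\label{hilbert}
The existential theory of the valued field $\FF((t))$ with constants for $t$ and the elements of $\FF$ is decidable. It is the existential theory of every henselian valued extension of $\FF(t)$ with residue field $\FF$ in which $t$ has least positive value.
\end{bigthm}

We note that the preprint~\cite{tian} is concerned with resolution of singularities in characteristic $p$. We have not verified it, and we make no use of it.

Several ideas in the proof have earlier sources. Additive polynomials enter the study of immediate extensions with Kaplansky~\cite{kaplansky}, and reduction modulo their images is used by van den Dries-Kuhlmann~\cite{dk}. The boundedness of points of wound groups goes back to Oesterl\'e~\cite{oesterle}, and the finiteness argument in Prop.~\ref{goodreduction} is modeled on that of Christol~\cite{christol}. Prop.~\ref{isogeny} is an analogue of the centrality of the graded pieces of the ramification filtration of Abbes-Saito~\cite{as}. Coarsenings of saturated valued fields are used in a related way by Anscombe-Kuhlmann~\cite{ak} and Jahnke-Kartas~\cite{jk}.

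Groups are affine group schemes of finite type, and they act on torsors from the right. A torsor over a polydisc is \emph{pointed} if a point of the fiber over the origin is given. Any section can be made pointed by a translation. Norms are non-archimedean, and $R^\circ$ and $R^{\circ\circ}$ denote the closed and open unit balls of a normed ring $R$. If $R$ is complete, then $(R^\circ,R^{\circ\circ})$ is a henselian pair. For a complete field $E$ we write $E\la z/r\ra$ for the algebra of the closed polydisc of radius $r$. If $V$ is an affine scheme over a trivially valued subfield $k$ of $E$, then the \emph{Gauss norm} on $E\otimes_kk[V]$ is the norm for which a $k$-basis of $k[V]$ is orthonormal, and $E\la V\ra$ is the completion.

\section{Wound groups}\label{wound}

\subsection{}In Sects.~\ref{wound}--\ref{descent}, $k$ is an infinite field of characteristic $p$ with a finite basis $(\beta_i)$ over $k^p$, and $k^s$ is a separable closure. A smooth unipotent $k$-group $U$, possibly disconnected, is \emph{wound} if it has no subgroup isomorphic to $\Ga$. We use the following results of Tits~\cite[B.1.13, B.3.2, B.3.4]{cgp}. The group $U$ is wound if and only if every morphism $\Aff^1\to U$ is constant. Its identity component $U^0$ is uniquely an extension of a wound group by a split group, compatibly with separable field extensions. A smooth commutative group killed by $p$ is the kernel of a separable additive polynomial on a vector group.

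Let $k\{\varphi\}$ be the ring of additive polynomials in one variable, in which every left ideal is principal. We also recall that $\operatorname{Hom}(-,\Ga)$ is an anti-equivalence from closed subgroups of vector groups to finitely generated $k\{\varphi\}$-modules~\cite[IV, \S3, 6.7]{dg}.

\begin{lemma}\label{center}
Let $U$ be a smooth unipotent group, let $Z$ be its scheme-theoretic center, and let $W$ be the largest smooth subgroup of $Z[p]$.

{\rm(i)} If $U$ is not wound, then $Z$ contains a copy of $\Ga$.

{\rm(ii)} If $U$ is wound, then so are $U/Z$ and $U/W$. Moreover, $W$ is non-trivial (resp.~of positive dimension) if $U$ is.
\end{lemma}

\begin{proof}
(i) Let $H$ be a minimal non-trivial split normal subgroup. The group $[H,U]$ is smooth, connected, normal, and smaller than $H$. Over $k^s$ it is generated by the images of the affine space $H$ under the maps $h\mapsto[h,u]$, so it is split. Hence it is trivial and $H$ is central.

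(ii) We may assume that $k=k^s$. A pointed map $\Aff^1\to U/Z$ acts on $U$ by conjugation. The orbits of rational points are constant, so the map is trivial. A pointed map to $U/Z[p]$ therefore lands in $Z/Z[p]$, which embeds in $Z$, so it is trivial as well. Finally, a pointed map to $U/W$ lands in $Z[p]/W$, which has only one rational point.

A non-trivial $U(k)$ has a central element of order $p$. If $\dim U>0$, let $C$ be the last non-trivial group among $U^0,[U^0,U],\dots$. Then the last non-trivial $p^jC$ is a connected subgroup of $W$.
\end{proof}

The letters $Z$ and $W$ keep this meaning below. By induction on $U$ we mean induction on the length of the sequence $U,U/W,\dots$.

\begin{lemma}\label{chain}
In a sequence $U_0\to U_1\to\cdots$ of surjections of wound groups, almost all maps are isomorphisms.
\end{lemma}

\begin{proof}
We may assume that all kernels are finite. Suppose first that $U_0$ is commutative and killed by $p$. After adding variables, it is the kernel of a map $\Phi\colon\Ga^m\to\Ga^l$ of degree at most $p$. We claim that a finite subgroup $F$ with $U_0/F$ wound has order at most $p^l$.

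A $k$-basis of $\operatorname{Hom}(F,\Ga)$ identifies $F$ with the kernel of an isogeny $f(w)=w^{(p)}-Cw$ of $\Ga^r$, where $p^r$ is the order of $F$. The inclusion of $F$ extends to a linear map $\iota\colon\Ga^r\to\Ga^m$. No non-zero linear form vanishes on $F$, so $\Phi\iota=C'f$ for a matrix $C'$. If $r>l$, then $C'$ kills a line $D$, and $\iota$ induces a map $D\to U_0/F$, which must be zero. Hence $\iota$ retracts $f^{-1}(D)$ onto $F$, and $f$ has a polynomial section over $D$. This is impossible because $f$ multiplies degrees by $p$. The claim follows.

In general we use induction on the dimension, the case of dimension zero being clear. The group $W_j$ maps to $W_{j+1}$, so we may assume that the maps $W_j^0\to W_{j+1}^0$ are surjective. The groups $U_j/W_j^0$ are finite over $U_j/W_j$ and hence wound. The induction hypothesis applies to them, and the first case applies to the $W_j^0$.
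\end{proof}

\subsection{}We give $k$ the trivial absolute value. A commutative normed $k$-algebra $R$ is \emph{good} if $|\sum\beta_ix_i^p|=\max|x_i|^p$ for all $x_i\in R$. Equivalently, the graded ring associated with the norm is geometrically reduced over $k$.

Let $W$ be a wound commutative group killed by $p$. We write it as the kernel of a separable additive polynomial
$$\Psi=\Psi^++\Theta,\qquad\Psi^+(u)=\sum_i\kappa_iu_i^{q_i},$$
where $\Psi^+$ consists of the leading terms in each variable and $\sum q_i$ is minimal. We put $q=\max q_i$. Then $\Psi^+$ has no non-trivial zero $a$ over $k$. Indeed, otherwise choose $i$ with $a_i\neq0$ and $q_i$ maximal. The substitution $u_i\mapsto a_iu_i$ and $u_j\mapsto u_j+a_ju_i^{q_i/q_j}$, for $j\neq i$, lowers the degree in $u_i$.

Since $k^s=k\otimes_{k^q}(k^s)^q$, there is no non-trivial zero over $k^s$, and hence none over a geometrically reduced algebra. So in a good algebra, with $[u]=\max|u_i|^{q_i}$, we have
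\begin{equation}\label{estimate}
|\Psi^+(u)|=[u],\qquad|\Theta(u)|\leqslant\max\{1,[u]^{1/p}\}.
\end{equation}
A $W$-torsor over an affine scheme has an equation $\Psi(u)=c$, where $c$ is unique modulo the image of $\Psi$. If we set all variables equal to zero except one that occurs linearly, we obtain a finite \'etale cover which splits the torsor.

If $T$ is an affine $k$-scheme of finite type and $c\in T(R)$, we let $|c|$ be the maximum of $1$ and the norms of a fixed finite set of coordinates.

\begin{lemma}\label{bounded}
Let $U$ be wound, let $Q\to T$ be a $U$-torsor, and let $f\in k[Q]$. There is a constant $C$ such that $|f(x)|\leqslant|c|^C$ whenever $R$ is good and $x\in Q(R)$ lies over $c$. In particular, $U(R)=U(R^\circ)$.
\end{lemma}

\begin{proof}
The map $Q\to Q/W$ is given by an equation $\Psi(u)=h$ with $h\in k[Q/W]$. The lemma follows from~(\ref{estimate}) by induction on $U$.
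\end{proof}

\section{Tight torsors}\label{tight}

\subsection{}\label{setting}Until the end of Sect.~\ref{descent} we fix a real valued field $M\supset k$, with valuation ring $\OO$ and maximal ideal $\mm$, that has the following properties.

(M1) $\OO=k\oplus\mm$ and $M=\bigoplus\beta_iM^p$.

(M2) There is a homomorphism $s\colon\mathbb{R}_{>0}\to M^*$ with $|s(r)|=r$.

(M3) A countable system of polynomial equations over $M$, in countably many unknowns each of which is confined to a closed ball, has a solution if every finite subsystem has one.

By (M3), $M$ is spherically complete, and a countable system of equations over $k$ has a solution in $k$ if every finite subsystem does. The algebra $M\la V\ra$ is good if $V$ is geometrically reduced. By (M2), every closed polydisc can be rescaled to the unit polydisc.

If $x=\sum\beta_ix_i^p$, we call the $x_i$ the \emph{components} of $x$. A closed subring of $M$ that contains $k$ and the image of $s$ is a field, by the geometric series. We call it \emph{admissible} if it contains the components of its elements. The smallest admissible field is the closure $N_0$ of $k[s(\mathbb{R}_{>0})]$. An \emph{exhaustion} of an admissible field $N$ is a directed family of closed subfields $A\supset k$ whose union is dense in $N$.

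Let $N\subset M$ be a closed subfield and $E$ an $N$-vector space. A norm on $E_M=E\otimes_NM$ is \emph{tight} if it is the tensor product norm of its restriction to $E$. Equivalently, for all $\eps>0$, every finite-dimensional subspace of $E$ has a basis with $\|\sum a_je_j\|\geqslant(1-\eps)\max|a_j|\|e_j\|$ for all $a_j\in M$. The use of such bases shows that tensor products preserve isometric inclusions and quotient norms. Hence tightness passes to subspaces and quotients, and for $e\in E$ and a subspace $E'\subset E$ we have
\begin{equation}\label{distance}
\dist(e,E')=\dist(e,E'_M).
\end{equation}

\subsection{}Let $N$ be admissible. A \emph{marked torsor} $(U,P,b)$ over $N$ consists of a smooth unipotent $k$-group $U$, a $U$-torsor $P$ over $N$, and a point $b\in P(M)$. The point identifies $M[P]$ with $M\otimes k[U]$, and we write $\|\cdot\|$ for the Gauss norm. We also fix a finite system $\Sigma$ of inequalities
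$$|\Pi_j(y)|<\vartheta_j,\qquad\Pi_j\in k[y_1,\dots,y_n],\quad\vartheta_j\in\mathbb{R}_{>0}.$$

\begin{definition}
The marked torsor is \emph{tight} if the Gauss norm on $N[P]\otimes_NM$ is tight. It is \emph{generic} if, in addition, $\|f-f(b)\|<|f(b)|$ for all non-zero $f\in N[P]$. A tight torsor \emph{solves} $\Sigma$ if there is $y\in N[P]^n$ with $\|\Pi_j(y)\|<\vartheta_j$ for all $j$.
\end{definition}

The quotient of a tight (resp.~generic) torsor by a normal subgroup scheme is tight (resp.~generic). For a generic torsor, evaluation at $b$ embeds $N[P]$ isometrically in $M$.

\begin{lemma}\label{automatic}
{\rm(i)} A marked torsor under a wound group is tight.

{\rm(ii)} Let $B$ be a vector group or a full group of unitriangular matrices, and let $b\in B(M)$. Suppose that, for all $\eps>0$, there is $a\in B(N)$ with $|b^{-1}a|\leqslant1+\eps$. Then $(B,B_N,b)$ is tight.
\end{lemma}

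\begin{proof}
(i) Since $N$ is admissible, the $p$th powers of an almost orthonormal family of $M$ over $N$ are again almost orthonormal. It follows that $R=M\otimes_NM$ is good. By Lemma~\ref{bounded}, the points $b\otimes1$ and $1\otimes b$ differ by an element of $U(R^\circ)$, so they define the same Gauss norm on $N[P]\otimes_NR$. On $N[P]\otimes_N(1\otimes M)$, the first is the tensor product norm and the second is $\|\cdot\|$.

(ii) The Gauss norms defined by the points $a$ are tight, and on every finite-dimensional subspace their ratios to $\|\cdot\|$ tend uniformly to $1$.
\end{proof}

\begin{lemma}\label{presentation}
Let $(U,P,b)$ be a marked torsor with $U$ wound, let an exhaustion of $N$ be given, and let $\eps>0$.

{\rm(i)} The torsor $P$ has a model over some member $A_0$ of the exhaustion.

{\rm(ii)} There is an embedding of $U$ in a unitriangular group $B$, independent of $\eps$, such that, for all large $A$, the model $P_A$ is the fiber of $B\to T=B/U$ over a point $c\in T(A)$ with $|c|\leqslant1+\eps$.

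{\rm(iii)} Let $f\in A_0[P]$. For all large $A$, we have $|f(x)|\leqslant(1+\eps)\|f\|$ whenever $R$ is good and $x\in P(R)$ lies over a contractive $k$-algebra map $A\to R$.

{\rm(iv)} If $R$ is good and $x\in P(R)$ lies over a contractive $k$-algebra map $N\to R$, then $x$ induces an isometry $N[P]\otimes_NR\to R\otimes k[U]$.
\end{lemma}

\begin{proof}
Let $E_0\subset k[U]$ be a finite-dimensional generating subspace which is stable under left translation, and choose a basis $(\phi_j)$ in which $U$ acts by unitriangular matrices. This embeds $U$ in $B$, and $T$ is smooth and affine. The twist $E\subset N[P]$ of $E_0$ has a flag whose graded pieces have distinguished generators. Given lifts $e_i$ of these, the formula $e_i(xu)=\sum g_{ij}(x)\phi_j(u)$ defines an isomorphism $g$ from $P$ onto the fiber over a point $c\in T(N)$. By the implicit function theorem, nearby points of $T(N)$ have isomorphic fibers, and some of them are defined over a member of the exhaustion. This proves~(i).

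By~(\ref{distance}) we can choose the $e_i$ over a large $A$ with $\|e_i\|$ arbitrarily close to $1$. Then $|g(b)^{\pm1}|$ and $|c|$ are arbitrarily close to $1$, which proves~(ii). By Lemma~\ref{bounded}, the same holds for $|g(x)^{\pm1}|$, uniformly in $x$. Since $E_0$ can be taken arbitrarily large, (iii) and~(iv) follow.
\end{proof}

Let $\chi\colon U\to\Ga$ be a homomorphism. As $H^1(N,\Ga)=0$, there is $z_\chi\in N[P]$, unique up to a constant, with $z_\chi(xu)=z_\chi(x)+\chi(u)$. We call $\chi$ \emph{rational} if $\dist(z_\chi(b),N)<1$.

\begin{lemma}\label{generic}
A tight torsor without non-zero rational characters is generic. Every tight torsor $(U,P,b)$ has a generic subtorsor $(U',P',b')$ with $b'\equiv b$ modulo $\mm$.
\end{lemma}

\begin{proof}
The reductions of the elements of $N[P]$ of norm at most $1$ form a subspace of $k[U]$, which is a subcomodule for right translation. If it equals $k$, then the torsor is generic. Otherwise its quotient by $k$ has a non-zero invariant vector, so it contains a character $\chi\neq0$. If $f$ reduces to $\chi$, then $\|z_\chi-f-z_\chi(b)\|<1$, and~(\ref{distance}) shows that $\chi$ is rational.

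For the second statement it suffices, by noetherian induction, to shrink $U$ when there is a rational $\chi\neq0$. Indeed, subtorsors through $b'$ carry the quotient norm and so are tight. Choose $a\in N$ with $|z_\chi(b)-a|<1$. If $d\chi\neq0$, then $\ker\chi$ is smooth, Hensel's lemma gives $b'\equiv b$ with $z_\chi(b')=a$, and we take the subtorsor $z_\chi=a$. If $\chi$ vanishes on $U^0$, then $\chi(U)$ is the kernel of a separable additive polynomial $f$. Here $f(z_\chi(b)-a)\in N\cap\mm$, so $z_\chi(b)\in N$ by Hensel's lemma, and we take the subtorsor $z_\chi=z_\chi(b)$.

In the remaining case $\chi=\sum\beta_i\chi_i^p$ with characters $\chi_i$. These are rational because $N$ is admissible, and one of them has a smaller order of vanishing at the identity. So this case reduces to the first.
\end{proof}

\begin{lemma}\label{split}
If a tight torsor $P$ solves $\Sigma$ and $H\subset U$ is a central copy of $\Ga$, then $P/H$ solves $\Sigma$.
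\end{lemma}

\begin{proof}
The $H$-equivariant functions $P\to\Ga$ form a non-empty coset of $N[P/H]$, and $k[U]$ contains such a function. By~(\ref{distance}) there is an equivariant $z\in N[P]$ with $\|z\|\leqslant1+\eps$. The tuple $y'(x)=y(x\cdot(-z(x)))$ is $H$-invariant. For $w\in H$ we have a finite expansion $\Pi_j(y(xw))=\sum f_m(x)w^m$ with $\|f_m\|<\vartheta_j$. Hence $\|\Pi_j(y')\|<\vartheta_j$ if $\eps$ is small.
\end{proof}

We say that $\Sigma$ is \emph{solved over $N$} if some tight torsor over $N$ solves it. By the last two lemmas, the torsor may then be taken generic with wound group.

\begin{prop}\label{chart}
Let $\mathcal{A}$ be a normed $N$-algebra with $y\in\mathcal{A}^n$ such that $\|\Pi_j(y)\|<\vartheta_j$ for all $j$. Suppose that the completion of $\mathcal{A}\otimes_NM$ is isometrically a product $M\la Q\ra\times R$, where $Q$ is a smooth affine $k$-scheme with a rational point. Then $\Sigma$ is solved over $N$.
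\end{prop}

\begin{proof}
Choose a finite-dimensional subspace $E\subset\mathcal{A}$ such that $E_M$ contains, up to errors of norm less than $1$, the idempotent $(1,0)$ and a set of generators of $k[Q]$. Choose a basis $e=(e_j)$ in which each $e_j$ has distance $1$ from the span of its predecessors. Since $M$ is spherically complete, $eb$ is orthonormal for some unitriangular matrix $b\in B(M)$. By~(\ref{distance}) there is $a\in B(N)$ such that the members of $ea$ have norm at most $1+\eps$, that is, $|b^{-1}a|\leqslant1+\eps$. Lemmas~\ref{automatic} and~\ref{generic} give a generic subtorsor $(U',P',b')$ of $(B,B_N,b)$. Let $N'$ be the closure of $N[P']$ in $M$.

The basis $eb'$ lies in $\mathcal{A}\otimes_NN'$ and has the same reduction as $eb$. Hence the closure of $\mathcal{A}\otimes_NN'$ contains $(1,0)$, and the corresponding factor $\mathcal{B}$ satisfies $\mathcal{B}^\circ/\mathcal{B}^{\circ\circ}=k[Q]$. As $Q$ is smooth, this identification lifts to an isometry $N'\la Q\ra\to\mathcal{B}$. Its completed base change to $M$ is an endomorphism of $M\la Q\ra$ at distance less than $1$ from the identity, and is therefore onto. By~(\ref{distance}), $N'\la Q\ra\to\mathcal{B}$ is onto as well.

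The rational point of $Q$ now gives a contractive map $\mathcal{A}\to N'$. Thus $\Sigma$ has a solution in $N'$, and hence in the dense subring $N[P']$.
\end{proof}

\section{Torsors on polydiscs}\label{discs}

\subsection{}\label{devissage}In this section $U$ is wound. Let $J$ be a pointed $U$-torsor, and suppose that $J/W$ has a pointed section. Its inverse image $J'$ is a pointed $W$-torsor. On a closed polydisc over $M$, a pointed map to $U/W$ is integral by Lemma~\ref{bounded} and has constant reduction, so it lifts to $U$. Hence, on such a polydisc, the class of $J'$ does not depend on the section, and $J$ is trivial if and only if $J'$ is.

For a power $n\leqslant q$ of $p$ we put $H_n=\sum_{q_i\leqslant n}\kappa_ik^{q_i}$. This is a $k^n$-subspace of $k$, and we choose a $k^q$-linear complement $C_n$. Every admissible $N$ is the orthogonal sum of $H_nN^q$ and $C_nN^q$. For a multi-index $I\neq0$, let $n(I)$ be the greatest common divisor of $q$ and the entries of $I$. A polynomial without constant term is \emph{reduced} if, for all $I$, the coefficient of $z^I$ lies in $C_{n(I)}M^q$.

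By descending induction on the degree, a polynomial over $N$ without constant term is the sum of a reduced polynomial and some $\Psi(g)$, with $g$ a tuple of polynomials over $N$. By Hensel's lemma, series of norm less than $1$ lie in the image of $\Psi$. So every pointed $W$-torsor on a closed polydisc is represented by a reduced polynomial.

\begin{lemma}\label{reduced}
Let $c$ be reduced and let $u$ be a tuple in $M\la z/r\ra$ with $u(0)=0$. Then $|c|\leqslant\max\{1,|c-\Psi(u)|\}$. If $|c-\Psi(u)|<1$, then $|c|<1$.
\end{lemma}

\begin{proof}
The coefficient of $z^I$ in $\Psi^+(u)$ lies in $H_{n(I)}M^q$, so $|c-\Psi^+(u)|=\max\{|c|,[u]\}$. If this number exceeds $1$, then it equals $|c-\Psi(u)|$ by~(\ref{estimate}). For the second statement we may therefore rescale and reduce to get $\bar c=\Psi(\bar u)$. If $\bar u\neq0$, the part of highest degree of the right-hand side is that of $\Psi^+(\bar u)$, which is non-zero and not reduced. So $\bar c=0$.
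\end{proof}

For a marked torsor $(U,P,b)$ over $N$, let $U_P$ be the inner form $\operatorname{Aut}_U(P)$. Its center is $Z$, and $b$ identifies it with $U$ over $M$.

\begin{lemma}\label{overconvergence}
Let $P$ have a model over a member $A$ of an exhaustion of $N$, and let $J$ be a pointed $U_P$-torsor on a polydisc over $A$ of radius greater than $\rho$. If $J$ is trivial over $M\la z/\rho\ra$, then it is trivial over $A'\la z/\rho'\ra$ for some member $A'$ and some $\rho'>\rho$.
\end{lemma}

\begin{proof}
By induction on $U$ and the remarks above, we may assume that $U=W$. On a larger polydisc the torsor is given by a polynomial $c$ with $c(0)=0$. Lemma~\ref{reduced} gives polynomials $g$ over $N$ with $|c-\Psi(g)|<1$ on the polydisc of radius $\rho$. This inequality persists if we approximate $g$ by polynomials over some $A'$ and increase the radius slightly.
\end{proof}

\subsection{}The next result shows that triviality on a single residue class forces good reduction everywhere.

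\begin{prop}\label{goodreduction}
Let $V$ be a connected affine $k$-scheme with an \'etale map $t\colon V\to\Aff^d$ and a rational point $v$ over the origin. Let $J$ be a $U$-torsor over $M\la V\ra$ which is trivial on the polydiscs $M\la t/r\ra$ around $v$ for all $r<1$. Then $J$ is the base change of a $U$-torsor $Q\to V$ that has a rational point over $v$.
\end{prop}

\begin{proof}
Suppose first that $U=W$, so that $J$ is given by some $c\in M\otimes k[V]$. We will find a tuple $g$ in $M\otimes k[V]$ with $|c-\Psi(g)|\leqslant1$.

The projection of $k$ onto $H_q$ has the form $a\mapsto\sum\kappa_i\lambda_i(a)^{q_i}$. Let $(\omega_\alpha)$ be a basis of $k$ over $k^q$. Each of the rings $k[V]$, $M\otimes k[V]$, and $M\la t/r\ra$ is free over its subring of $q$th powers on the elements $\omega_\alpha t^I$ with $0\leqslant I_j<q$. We define additive operators $\Lambda=(\Lambda_i)$ on these rings by
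$$\Lambda_i(\omega_\alpha t^If^q)=\begin{cases}\lambda_i(\omega_\alpha)\,t^{I/q_i}f^{q/q_i}&\text{if $q_i$ divides $I$,}\\0&\text{otherwise.}\end{cases}$$
Then $\Lambda\Psi^+=\operatorname{id}$ and $[\Lambda f]\leqslant|f|$. Put $g_0=0$ and $g_{m+1}=\Lambda(c-\Theta g_m)$, and let $R=\max\{1,|c|\}$. A solution of $\Psi(u)=c$ in $M\la t/r\ra$ satisfies $u=\Lambda(c-\Theta u)$, so~(\ref{estimate}) gives $[u-g_m]\leqslant R^{1/p^m}$. The Gauss norm on $M\otimes k[V]$ is the supremum of the norms on these polydiscs, because $k[V]$ embeds in $k[[t]]$. Hence, in the Gauss norm and for $m'\geqslant m$,
$$|c-\Psi(g_m)|\leqslant R^{1/p^m},\qquad[g_{m'}-g_m]\leqslant R^{1/p^m}.$$

Choose a normal compactification of $V$ whose boundary is the support of an effective Cartier divisor. The operators $f\mapsto\Lambda_i(f)^{q_i}$ are $k[V]^q$-linear, so they raise pole orders along this divisor by at most a constant $C$. If $f$ has pole order at most $a$, then $\Theta\Lambda f$ has pole order at most $(a+C)/p$. It follows that the $g_m$ lie in one finite-dimensional $M$-vector space. This space is spherically complete, so there is $g$ with $[g-g_m]\leqslant R^{1/p^m}$ for all $m$. Then $|c-\Psi(g)|\leqslant1$.

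Thus $J$ is given by an element $h\in k[V]$. The fiber at $v$ has an $M$-point, which is integral, so we may assume that $h(v)=0$. In particular, $J$ is split by a connected finite \'etale cover of $V$ with a rational point over $v$.

Such a cover again satisfies the hypotheses on $V$. By~\ref{devissage} and induction on $U$, a general $J$ is therefore split by a cover $V'$ of this kind. The descent datum lies in $U(M\la V'\times_VV'\ra^\circ)$ by Lemma~\ref{bounded}. So $J$ extends to a torsor over $M\la V\ra^\circ$. By Hensel's lemma this torsor is the base change of its reduction $Q$.
\end{proof}

\subsection{}We also need a criterion for triviality on a product. A \emph{covering} of a closed polydisc over $M$ will mean a pointed map from another closed polydisc which is isometric on functions. We write $\mathbf{e}_j$ for the $j$th coordinate vector.

\begin{lemma}\label{product}
Let $J$ be a pointed $U$-torsor over $M$ on the region $|z_j|<1$, $|\xi|\leqslant1$, which is trivial on $z=0$. Suppose that, for every $r<1$, there are radii $r\leqslant r_j<1$, a covering $x$ of the polydisc $|z_j|\leqslant r_j$, and a covering $x'$ of its product with $|\xi|\leqslant1$, such that

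{\rm(a)} $J(x,\xi)$ is trivial, and

{\rm(b)} $J(x'+h\mathbf{e}_j)\cong J(x')$ for every coordinate $z_j$, where $h$ is a new variable with $|h|\leqslant r$.

\noindent Then $J$ is trivial on every closed polydisc of the region centered at the origin.
\end{lemma}

\begin{proof}
We may normalize the isomorphisms in~(b) to be the identity at $h=0$. By induction $J/W$ is trivial, and by~\ref{devissage} the $W$-torsors $J'$ on the various polydiscs are compatible and satisfy the same hypotheses. So we may assume that $U=W$.

Fix $r$, rescale the $r_j$ to $1$, and represent $J$ by a reduced polynomial $c$. We claim that $R=|c|$ is at most $r^{-2q}$. Suppose not, so that $R^{1/p}r^{-q}<R$. Let $\bar c\in k[z,\xi]$ be the reduction of $c/s(R)$, and let $n$ be the greatest common divisor of $q$ and all exponents in $\bar c$. The coverings induce injections of $k[z,\xi]$ into polynomial rings. Let $\partial^{(n)}$ denote the divided derivative of order $n$.

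By~(a), the pull-back of $\bar c$ along $(x,\xi)$ has the form $\Psi^+(\bar u)$. So its coefficients lie in $H_q$, and those of the pull-back of $\partial_\xi^{(n)}\bar c$ lie in $H_n$. By~(b), we have $c(x'+h\mathbf{e}_j)-c(x')=\Psi(u)$ on $|h|\leqslant r$, and $[u]\leqslant R$. The coefficient of $h^n$ in $\Theta(u)$ has norm at most $R^{1/p}r^{-q}<R$. So the pull-back of $\partial_{z_j}^{(n)}\bar c$ along $x'$ has coefficients in $H_n$.

Now a polynomial $f$ in the $n$th powers of the variables has coefficients in $H_n$ if its pull-back does. Indeed, apply to the coefficients a $k^n$-linear form $k\to k^n$ that kills $H_n$; on such $f$ this operation commutes with pull-back. If $n=q$, we conclude that $\bar c$ has coefficients in $H_q\cap C_q=0$. If $n<q$, some monomial of $\bar c$ has an exponent that is not divisible by $pn$. Its coefficient lies in $C_n$, and a non-zero integer multiple of it occurs in the corresponding derivative, so it also lies in $H_n$. In both cases we have a contradiction, and the claim follows.

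Let $c_0$ be a reduced representative on $|z_j|\leqslant r_0$, $|\xi|\leqslant1$. Letting $r$ tend to $1$, we find from Lemma~\ref{reduced} that $|c_0|\leqslant1$. The terms that involve only $\xi$ have norm less than $1$, because $J$ is trivial on $z=0$. The other terms have norm less than $1$ as soon as $r_0$ is decreased. Since $r_0<1$ is arbitrary, the lemma follows.
\end{proof}

\section{Translations}\label{translations}

\subsection{}\label{torus}A \emph{system of translations} on an admissible field $N$ consists of the following data:

(i) an exhaustion of $N$ whose union contains the image of $s$;

(ii) an inverse system of smooth commutative $k$-groups $\Gamma_A$ indexed by the exhaustion, with formal completions $\hat\Gamma_A$ at the identity;

(iii) compatible $k$-algebra maps $\tau\colon A\to A[[\hat\Gamma_A]]$ which are coactions and for which all coefficients of $\tau(a)$ have absolute value at most $|a|$.

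If $R$ is a complete normed $N$-algebra and $\gamma$ is a point of $\hat\Gamma_A$ with coordinates in $R^{\circ\circ}$, we obtain a contractive map $\tau_\gamma\colon A\to R$ with $|\tau_\gamma(a)-a|<|a|$ for $a\neq0$. The pull-back of a torsor $P$ over $A$ along $\tau_\gamma$ is denoted by $P_\gamma$.

\begin{definition}\label{frame}
Let $\mathbb{G}$ be the additive or the multiplicative formal group, with law $t*t'$. A \emph{frame} at $A$ is a sequence of homomorphisms $\psi_1,\dots,\psi_i\colon\mathbb{G}\to\hat\Gamma_A$ with the following property. For every $A'\supset A$ there are a power $\nu$ of $p$ and points $\delta_j(t)$ of $\hat\Gamma_{A'}$ over $k[[t^{1/\nu}]]$ whose images in $\hat\Gamma_A$ have the form
$$\psi_j(t)+\sum_{l<j}\psi_l(\alpha_{lj}(t)).$$
If $i>1$, we also require that $\mathbb{G}$ be additive and that $\tau$ fix the image of $s$.
\end{definition}

The field $N_0$ has the following system of translations. For a finitely generated subgroup $\Delta\subset\mathbb{R}_{>0}$, let $A$ be the closure of $k[s(\Delta)]$, let $\Gamma_A$ be the torus with character group $\Delta$, and let $\tau$ multiply $s(r)$ by the character $r$. A homomorphism $\ell\colon\Delta\to\mathbb{Z}$ defines a frame of length one that acts by $s(r)\mapsto s(r)(1+t)^{\ell(r)}$. Indeed, $\ell$ extends to a homomorphism from any larger group to $\mathbb{Q}$.

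\subsection{}The remaining steps of our filtration of $M$ are given by the following result.

\begin{prop}\label{step}
Let $N\neq M$ be admissible. There is an inverse sequence of generic torsors $(\Gamma_n,Y_n,x)$ over $N$, under subgroups of vector groups and with faithfully flat transition maps, such that:

{\rm(i)} The closure $N'$ of $\bigcup N[Y_n]$ in $M$ is admissible and larger than $N$.

{\rm(ii)} The actions of the $\Gamma_n$ on the closures $A_n$ of the $N[Y_n]$ form a system of translations on $N'$. At every $A_n$ there is a frame which gives an isomorphism $\hat{\mathbb{G}}_a^d\to\hat\Gamma_n$.
\end{prop}

\begin{proof}
Consider the $k\{\varphi\}$-module
$$\mathcal{S}=\{a\in M\mid\dist(a,N)\leqslant1\}/(N+\mm).$$
It is non-zero, and every element is uniquely of the form $\sum\beta_i\chi_i^p$. Choose a non-zero element, and let $\mathcal{T}_n$ be the submodule generated by its iterated components of depth at most $n$. Enumerate these components as $\chi_1,\chi_2,\dots$ by increasing depth. The module of additive relations among the $\chi_j$ is free, and it has a basis $(\Phi_l)$ of which an initial segment spans the relations among $\chi_1,\dots,\chi_m$, for each $m$.

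The linear parts of the $\Phi_l$ are linearly independent. Indeed, if $\sum a_l\Phi_l$, with $a_l\in k$, has no linear part, then it equals $\sum\beta_i(\Phi_i')^p$. The $\Phi_i'$ are relations by the uniqueness of components, and expanding them in the basis gives $a_l=0$.

Choose lifts $x_j$ of the $\chi_j$, and $c_l\in N$ with $\Phi_l(x)-c_l\in\mm$. By Hensel's lemma, any finitely many of the equations $\Phi_l(x)=c_l$ can be satisfied after changing the $x_j$ by elements of $\mm$. By (M3) all of them can be satisfied after changing the $x_j$ by elements of $\OO$. This does not affect the classes $\chi_j$, since $\OO\subset N+\mm$.

The equations that involve only the generators of $\mathcal{T}_n$ define a torsor $Y_n$ under a smooth group $\Gamma_n$ with $\operatorname{Hom}(\Gamma_n,\Ga)=\mathcal{T}_n$. It is tight by Lemma~\ref{automatic}(ii) and generic by Lemma~\ref{generic}. The map $\Gamma_{n+1}\to\Gamma_n$ is faithfully flat and has zero differential. The components of each $x_j$ are again among the $x_j$, up to elements of $N$. This proves~(i). The coaction on $N[Y_n]$ is isometric, so it extends to $A_n$.

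It remains to construct frames. A suitable linear projection identifies $\hat\Gamma_m$ with a power of $\hat{\mathbb{G}}_a$. So $\hat{\mathcal{T}}_m=\operatorname{Hom}(\hat\Gamma_m,\hat{\mathbb{G}}_a)$ is a finite free module over the local ring $k[[\varphi]]$, in which every left ideal is principal. These modules form an increasing sequence, and every element of $\hat{\mathcal{T}}_m$ has unique components in $\hat{\mathcal{T}}_{m+1}$. Let $\mathcal{E}=\bigcup_\nu k[[\varphi]]t^{1/\nu}$ be the module of additive series. We claim that every non-zero submodule $\mathcal{K}\subset\hat{\mathcal{T}}_n$ has a surjection onto $k[[\varphi]]t$ which, for each $m\geqslant n$, extends to a map $\hat{\mathcal{T}}_m\to\mathcal{E}$.

Let $\mathcal{K}_\infty$ be the module generated by $\mathcal{K}$ and its iterated components, and put $\mathcal{K}_m=\mathcal{K}_\infty\cap\hat{\mathcal{T}}_m$. An element of $\mathcal{K}_m$ with zero differential on $\hat\Gamma_m$ has its components in $\mathcal{K}_m$. By Nakayama's lemma, $\mathcal{K}_m$ is a direct summand of $\hat{\mathcal{T}}_m$. It therefore suffices to find a map $\mathcal{K}_\infty\to\mathcal{E}$ that takes $\mathcal{K}$ onto $k[[\varphi]]t$.

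Such a map exists on each $\hat{\mathcal{T}}_{m'}$: take a coordinate that is non-zero on $\mathcal{K}$ and replace $t$ by a suitable root. For infinitely many $m'$, the same basis element of $\mathcal{K}$ goes to a series with non-zero linear term. Passing to components divides the order of a series by at most $p$. Hence, for $m'$ large, the map takes the finitely generated module $\mathcal{K}_m$ into $k[[\varphi]]t^{1/\nu_m}$, with $\nu_m$ independent of $m'$. The desired map on $\mathcal{K}_\infty$ is thus described by a countable system of polynomial equations for the coefficients, every finite part of which has a solution in $k$. The claim follows from (M3).

We apply the claim to $\hat{\mathcal{T}}_n$, then to the kernel of the resulting surjection, and so on. This gives a basis $z_1,\dots,z_d$ of $\hat{\mathcal{T}}_n$ and, for all $m$ and $j$, a map $\hat{\mathcal{T}}_m\to\mathcal{E}$ with $z_j\mapsto t$ and $z_l\mapsto0$ for $l>j$. These maps are the points $\delta_j$, and the basis dual to $(z_j)$ is the frame.
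\end{proof}

\section{Descent of solutions}\label{descent}

\subsection{}Let $N$ be an admissible field with a system of translations. Let $(U,P,b)$ be a generic torsor over $N$ with $U$ wound and with a model over $A$, and let $\psi_1,\dots,\psi_i$ be a frame at $A$. We put $\psi=\psi_i$ and $z=(z_1,\dots,z_{i-1})$, and we write $P(z,t)$ for the pull-back of $P$ at the point $\sum\psi_j(z_j)+\psi(t)$. In this subsection we assume that $P(z,0)$ is trivial over $M\la z/r\ra$ for all $r<1$.

We fix $0<\rho<1$ and put $\xi=t/s(\rho)$. Contracted products with $Z$-torsors are written additively. For a pointed $Z$-torsor $D$ over $\Aff^1_k$, we consider the condition that there be a pointed isomorphism
\begin{equation}\label{local}
P(0,t)\cong P+D(\xi)\quad\text{over $A'\la t/\rho'\ra$, for some $A'$ and $\rho'>\rho$.}
\end{equation}
Given a point $\gamma$ of $\hat\Gamma_{A'}$, we may apply $\tau_\gamma$ to the coefficients and obtain
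\begin{equation}\label{moved}
P_{\gamma+\psi(t)}\cong P_\gamma+D\big(t/\tau_\gamma(s(\rho))\big),\qquad|t|\leqslant\rho'.
\end{equation}

\begin{lemma}\label{box}
If~{\rm(\ref{local})} holds, then $P(z,t)-D(\xi)$ is trivial over $M\la z/r,\xi\ra$ for all $r<1$.
\end{lemma}

\begin{proof}
We may assume that $i>1$, and we verify the hypotheses of Lemma~\ref{product}. Let $r<1$. By Lemma~\ref{overconvergence} we may enlarge $A'$ so that $P(z,0)\cong P$ over $A'\la z/r\ra$. It follows that $P_{\gamma+\psi_j(h)}\cong P_\gamma$ for $j<i$, $|h|\leqslant r$, and every point $\gamma$ of $\hat\Gamma_{A'}$.

Let $\delta_j$ and $\alpha_{lj}$ be as in Def.~\ref{frame}. Put $r_i=\rho$, and choose $r_{i-1},\dots,r_1\in[r,1)$ in turn such that $|\alpha_{lj}(t_j)|<r_l$ on $|t_j|\leqslant r_j$ for $l<j$. The $l$th coordinate of the image of $\gamma=\sum_{j\leqslant i}\delta_j(t_j)$ is $t_l$ plus terms of smaller norm. So $\gamma$ defines a covering $x'$ by a polydisc with coordinates $t_j^{1/\nu}$, and condition~(b) holds. Likewise $\sum_{j<i}\delta_j(t_j)$ defines a covering $x$. By~(\ref{moved}), $P(x,t)-D(\xi)\cong P(x,0)$, which is trivial. This is condition~(a).
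\end{proof}

\begin{prop}\label{isogeny}
Suppose that $P(0,t)$ is trivial over $M\la t/r\ra$ for all $r<\rho$. Then there are an isogeny $f\colon\Ga\to\Ga$ over $k$ with kernel $F$ and a homomorphism $\iota\colon F\to Z$ such that~{\rm(\ref{local})} holds for the torsor $D$ induced by $f$ and $\iota$.
\end{prop}

\begin{proof}
We use induction on $U$. Let $I=\operatorname{Isom}_U(P,P(0,t))$. This is a pointed $U_P$-torsor, which $b$ identifies with $P(0,t)$ over $M$.

We first find some $D$ for which~(\ref{local}) holds. By induction there is an isogeny $\xi=f_0(w)$ over which $I/W$ has a pointed section defined over $N\la w\ra$. Its inverse image is a $W$-torsor which, by~\ref{devissage}, is trivial over $M\la w/r\ra$ for all $r<1$. By Lemma~\ref{reduced}, this torsor is given over $N$ by a polynomial of norm at most $1$, and hence by a polynomial in $wk[w]$. We obtain a smooth pointed affine curve $C$ over $k$, finite and flat over the $\xi$-line, and a section of $I$ over $N\la C\ra$. Put $C'=C\times_{\Aff^1}C$ and let $\omega\in U_P(N\la C'\ra)$ be the descent datum.

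By Prop.~\ref{goodreduction}, over $M\la\xi\ra$ the torsor $I$ is the base change of a $U$-torsor $Q$ over $\Aff^1_k$. The section over $M\la C\ra$ is integral by Lemma~\ref{bounded}. We view $\omega$ as a map from $P$ to $U$ with $\omega(xu)=u^{-1}\omega(x)u$. Then $\omega(b)$ is integral, and its reduction $\bar\omega\in U(C')$ is a descent datum for $Q$.

For $g\in k[U]$, expand $g\circ\omega$ in a $k$-basis of $k[C']$. The coefficients $g_\alpha\in N[P]$ tend to zero and satisfy $|g_\alpha(b)|\leqslant1$. Since $P$ is generic, $\|g_\alpha-g_\alpha(b)\|<1$. This says that $\bar\omega$ is invariant under conjugation, so it takes values in $Z$. Hence $Q$ is induced from a pointed $Z$-torsor $D$. Now~(\ref{local}) follows from Lemma~\ref{overconvergence} applied to $I-D$.

We next show that $D$ is multiplicative after a Frobenius pull-back. Take $\gamma=\delta_i(t')$ in~(\ref{moved}), where $t'=s(\rho)\eta^\nu$. By Lemma~\ref{box}, the $U$-torsor induced from
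$$D\big((t*t')/s(\rho)\big)-D(\eta^\nu)-D\big(t/\tau_\gamma(s(\rho))\big)$$
has a section over $M\la\xi,\eta\ra$. The section is integral by Lemma~\ref{bounded}, so we may reduce it. As $U/Z$ is wound, a pointed section over $k[\xi,\eta]$ lies in the $Z$-torsor. Thus there is a pointed isomorphism
\begin{equation}\label{multiplicative}
D(\xi+\eta^\nu)\cong D(\xi)+D(\eta^\nu).
\end{equation}
Maps from affine spaces to $Z$ are constant, so pointed isomorphisms of $Z$-torsors over affine spaces are unique. Therefore~(\ref{multiplicative}) makes the total space $H$ of $D(\eta^\nu)$ a central extension of $\Ga$ by $Z$. The push-out $G=H\times^ZU$ is a smooth unipotent group, which is an extension of $\Ga$ by $U$.

We claim that $G$ is not wound. Fix $\rho<r<\min\{\rho',1\}$ and let $\eps>0$. Enlarge $A'$ so that it contains $s(\rho)^{1/\nu}$ and so that $P$ is the fiber of $B\to T$ over a point $c\in T(A')$ with $|c|\leqslant1+\eps$, as in Lemma~\ref{presentation}. For this $A'$, take $\gamma=\delta_i(s(r))$ in~(\ref{moved}), and let $t$ be the inverse of $s(r)$ in $\mathbb{G}$. The left-hand side is a fiber of $P(z,0)$, so it has an $M$-point. The argument of $D$ has the form $\eta_0^\nu$ with $|\eta_0|=(r/\rho)^{1/\nu}$. Hence the $G$-torsor $B\times^UG\to T$ has an $M$-point over $\tau_\gamma(c)$ at which the function $\eta$ takes the value $\eta_0$. If $G$ were wound, Lemma~\ref{bounded} would give $(r/\rho)^{1/\nu}\leqslant(1+\eps)^{C}$ with $C$ independent of $\eps$. This is false for small $\eps$, and the claim follows.

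So $G$ contains a copy of $\Ga$. It lies in $H$, because $G/H=U/Z$ is wound, and it maps to the $\eta$-line by an isogeny $f_1$, because $U$ is wound. Put $f=f_1^\nu$. We have found a pointed section $j(w)$ of $D$ over $\xi=f(w)$. Substitute $\xi=f(w)$ and $\eta=f_1(w')$ in~(\ref{multiplicative}). By uniqueness, $j(w+w')$ corresponds to $j(w)+j(w')$. Letting $w$ range over $F=\ker f$, we see that $j$ restricts to a homomorphism $\iota\colon F\to Z$ and is equivariant for it. Hence $D$ is induced by $f$ and $\iota$. This completes the proof.
\end{proof}

\subsection{}We now use the local description to reduce the group of the torsor.

\begin{prop}\label{constant}
Let $N$ have a system of translations, and suppose that $\Sigma$ is solved over $N$. Then it is solved by a generic torsor $P$ with wound group such that $P$ and the tuple $y$ are defined over some $A$, and such that, for every frame at $A$, the torsor $P(z,t)$ is trivial over $M$ on all closed polydiscs of radius less than $1$.
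\end{prop}

\begin{proof}
By Lemma~\ref{chain}, there is a generic torsor $P$ with wound group that solves $\Sigma$ while no proper quotient with wound group does. By Lemmas~\ref{center}(i) and~\ref{split}, no proper quotient at all solves $\Sigma$. We may assume that $P$ and $y$ are defined over a member of the exhaustion. By Lemma~\ref{presentation}(iii) we can choose $A$ so large that $|\Pi_j(y(x))|<\vartheta_j$ for every point $x$ of $P$ that lies over a contractive $k$-algebra map from $A$ to a good algebra.

We argue by induction on the length of the frame, so we may assume that $P(z,0)$ is trivial on all closed polydiscs of radius less than $1$. Let $\rho$ be the supremum of the $r<1$ for which $P(0,t)$ is trivial over $M\la t/r\ra$. It is positive by the implicit function theorem. If $\rho=1$, then Lemma~\ref{overconvergence} gives~(\ref{local}) with $D$ trivial for every radius less than $1$, and Lemma~\ref{box} gives the statement.

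Suppose that $\rho<1$, and let $f$ and $\iota$ be as in Prop.~\ref{isogeny}. Then $\iota$ is non-trivial, by the choice of $\rho$. The total space of $P+D$ is $P^+=P\times^F\Ga$. Marked by $(b,0)$, it is a tight torsor under $U^+=U\times^F\Ga$. The isomorphism~(\ref{local}) gives a point $x$ of $P$ with values in the good algebra $M\la U^+\ra$ that lies over $\tau_{\psi(t)}$. The tuple $y(x)$ satisfies $\Sigma$ and lies in the closure of $N[P^+]$. So $P^+$ solves $\Sigma$. The image of $\Ga$ in $U^+$ is a central copy of $\Ga$. By Lemma~\ref{split}, the quotient $P/\iota(F)$ solves $\Sigma$, contrary to the choice of $P$.
\end{proof}

\begin{theorem}\label{approximation}
If $\Sigma$ has a solution in $M$, then it has a solution in the group ring $k[s(\mathbb{R}_{>0})]$.
\end{theorem}

\begin{proof}
Starting with $N_0$, we form a well-ordered chain of admissible fields $N_\alpha$ that ends with $M$. We use Prop.~\ref{step} at successor ordinals and the closure of the union at limit ordinals. The trivial torsor solves $\Sigma$ over $M$. Let $\alpha$ be minimal such that $\Sigma$ is solved over $N_\alpha$.

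If $\alpha$ were a limit ordinal, then a torsor with wound group that solves $\Sigma$ would descend, together with an approximation of $y$, to an earlier field of the chain by Lemma~\ref{presentation}(i). It would be tight there by Lemma~\ref{automatic}(i). So $\alpha$ is not a limit ordinal.

Suppose that $\alpha$ is a successor, and write $N\subset N'$ for the last step. Let $P$ and $A=A_n$ be as in Prop.~\ref{constant}. Since the $Y_m$ are generic, the completion of $A\otimes_NM$ is $M\la\Gamma_n\ra$, and that of $N'\otimes_NM$ is $M\la\Gamma_\infty\ra$, where $\Gamma_\infty=\lim\Gamma_m$. The pull-back of $P$ to $M\la\Gamma_n^0\ra$ is trivial on the polydiscs of radius less than $1$ around the identity, because a frame provides formal coordinates there. Moreover, $\Gamma_n^0$ is \'etale over an affine space by a linear projection. By Prop.~\ref{goodreduction}, the pull-back comes from a $U$-torsor $Q\to\Gamma_n^0$ with a rational point.

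Put $Q_\infty=Q\times_{\Gamma_n}\Gamma_\infty$. We apply Lemma~\ref{presentation}(iv) to the tautological point of $P$ over the good algebra $M\la Q_\infty\ra$. It shows that, in the completion of
$$N'[P]\otimes_NM=N'[P]\otimes_{N'}(N'\otimes_NM),$$
the factor cut out by the idempotent of $\Gamma_n^0$ is isometric to $M\la Q_\infty\ra$. The closure of $A[P]\otimes_NM$ contains this idempotent, and its corresponding factor is $M\la Q\ra$. By Prop.~\ref{chart} with $\mathcal{A}=A[P]$, the system $\Sigma$ is solved over $N$. This contradicts the minimality of $\alpha$.

Hence $\alpha=0$. Let $P$ and $A$ be as in Prop.~\ref{constant}, where $A$ is the closure of $k[s(\Delta)]$ as in~\ref{torus}. It suffices to show that $U$ is trivial. If it is not, it has a non-trivial wound commutative quotient killed by $p$, and the quotient torsor is given by an equation $\Psi(u)=c$ with $c\in k[s(\Delta)]$.

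For $r\in\Delta$, let $n(r)$ be the largest divisor $n$ of $q$ for which $r$ is an $n$th power in $\Delta$. We can change $c$ modulo the image of $\Psi$ so that, for all $r>1$, the coefficient of $s(r)$ lies in $C_{n(r)}$. Indeed, we treat the terms in decreasing order, and the process stops because each $r>1$ has only finitely many $p$-power roots in $\Delta$. If now $|c|\leqslant1$, then the $M$-point of the quotient torsor reduces to a $k$-point, which lifts to an $N_0$-point. Some non-zero function vanishes at this point, which contradicts genericity.

So $c$ has a leading term $\kappa s(r)$ with $r>1$. Let $p^a$ be the largest power of $p$ such that $r$ is a $p^a$th power in $\Delta$, and choose $\ell\colon\Delta\to\mathbb{Z}$ with $\ell(r)=p^am$ and $m$ prime to $p$. Let $\psi$ be the associated frame. On a disc of radius close to $1$, the series $\tau_{\psi(t)}(c)-c$ has norm greater than $1$, and its leading term is $m\kappa s(r)t^{p^a}$. The series lies in the image of $\Psi$, so~(\ref{estimate}) gives $m\kappa\in H_{n(r)}$. This contradicts $0\neq\kappa\in C_{n(r)}$. The theorem follows.
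\end{proof}

\section{Rational places}\label{places}

\subsection{}Thm.~\ref{approximation} does not apply directly to the fields in Thm.~\ref{main}, because (M3) forces us to enlarge the residue field. The point of the next lemma is that the larger residue field itself carries a valuation of the kind considered in Thm.~\ref{main}.

\begin{lemma}\label{ultrapower}
Let $K$ be an infinite field with $[K:K^p]<\infty$. Let $L$ be a finitely generated extension with a real valuation, trivial on $K$, whose residue field $\bar L$ is separable over $K$. Then $L$ embeds isometrically in a field $M$ as in~{\rm\ref{setting}} such that $K\subset k$ and such that $k$ has a valuation, trivial on $K$, whose residue field is an ultrapower of $\bar L$.
\end{lemma}

\begin{proof}
The field $\bar L$ has finite transcendence degree over $K$ and hence finite degree of imperfection. Extend a $p$-basis of $K$ to one of $\bar L$ and lift the new elements to $L$. Their residues are algebraically independent over $K$, so the lifts generate a trivially valued field $K_1\supset K$. Let $(\beta_i)$ be the monomial basis of $K_1$ over $K_1^p$. Let $M_0$ be a spherically complete extension of $L$ with value group $\mathbb{R}_{>0}$ and residue field $\bar L$. The orthogonal sum $\bigoplus\beta_iM_0^p$ is spherically complete and contains every element of $M_0$ up to a smaller error, so it equals $M_0$.

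Fix a non-principal ultrafilter on $\mathbb{N}$. Let $M$ be the ring of bounded sequences in $M_0$ modulo those whose absolute values tend to zero along the ultrafilter. This is a real valued field with $M=\bigoplus\beta_iM^p$. It satisfies (M3) by the diagonal argument: as $n$th term of a solution, take a solution in $M_0$ of the first $n$ equations up to an error $1/n$. We get (M2) by applying (M3) to choose compatible roots for each member of a $\mathbb{Q}$-basis of $\mathbb{R}_{>0}$. In the residue field $k$ of $M$, the classes of the sequences in $M_0^\circ$ form a valuation ring that contains $K$ and whose residue field is the ultrapower of $\bar L$.

It remains to lift $k$. Let $k_1\subset\OO$ be a subfield that is maximal subject to $K_1\subset k_1=\bigoplus\beta_ik_1^p$. Then $k$ is separable over $k_1$. For $a\in k$, let $S$ be the $k_1$-algebra generated by $a$ and its iterated components. Every finitely generated subalgebra of $S$ is generically smooth over $k_1$, and so lifts to $\OO$ by Hensel's lemma. By (M3) the algebra $S$ lifts, and so does its fraction field. Hence $a\in k_1$ by maximality.
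\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
It suffices to treat finitely generated extensions, and we use induction on the transcendence degree $d$. We may assume that the valuation is non-trivial. Its coarsening of rank one has a residue field of transcendence degree less than $d$, in which $K$ is existentially closed by induction. So we may assume that the valuation is real. The residue field is separable over $K$, and hence so is $L$.

Write $L=K(x_0,\dots,x_d)$ with $|x_j|\leqslant1$, where $x$ is a zero of an irreducible polynomial $g$ over $K$ and $\partial_0g(x)\neq0$. Choose a polynomial $f$ over $K$ with $0<|f(x)|<1$, and put $h=f\cdot\partial_0g$. Let $M$ and $k$ be as in Lemma~\ref{ultrapower}, let $a_j\in k$ be the residue of $x_j$, and put $\vartheta=|h(x)|/2$. The system
$$|y_j-a_j|<1,\qquad|g(y)|<\vartheta^2,\qquad|1-y'h(y)|<1,\qquad|y'|<\vartheta^{-1}$$
has the solution $(x,h(x)^{-1})$ in $M$. By Thm.~\ref{approximation} it has a solution in some $k[s(\Delta)]$, and this solution satisfies $|g(y)|<|h(y)|^2$.

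Choose a homomorphism $\ell\colon\Delta\to\mathbb{Z}$ that strictly reverses the order on the finite set consisting of $1$ and the supports of the $y_j$, $g(y)$, and $h(y)$. The substitution $s(r)\mapsto\pi^{\ell(r)}$ gives a tuple in $k[\pi]$ that is congruent to $a$ and at which the order of $g$ exceeds twice that of $h$. Newton's method then gives $\tilde y\in k[[\pi]]^{d+1}$ with $\tilde y\equiv a$, $g(\tilde y)=0$, and $h(\tilde y)\neq0$.

Let $L'=K(\tilde y)\subset k((\pi))$. Its transcendence degree over $K$ is at most $d$. The $\pi$-adic valuation is non-trivial on $L'$, since $f(\tilde y)\neq0$ and $f(a)=0$. Hence the residue field $k'\subset k$ of $L'$ has transcendence degree less than $d$. It inherits from $k$ a valuation whose residue field embeds over $K$ in an ultrapower of $\bar L$. By induction, $K$ is existentially closed in $k'$.

In particular, $k'$ is separable over $K$, so by Cohen's theorem the completion of $L'$ is $K$-isomorphic to $k'((t))$. The field $k'$ embeds over $K$ in an elementary extension $K^*$ of $K$. Since $K^*$ is large, $K$ is existentially closed in $K^*((t))$ and hence in $L'$. Therefore the hypersurface $g=0$ has a smooth $K$-point. As $K$ is large, its $K$-points are Zariski dense, and this means that $K$ is existentially closed in $L$; see~\cite{pop}.
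\end{proof}

\subsection{}We conclude with the application to local fields, following~\cite{adf}.

\begin{proof}[Proof of Thm.~\ref{hilbert}]
Let $\mathbf{T}$ be the theory of henselian valued extensions of $\FF(t)$ with residue field $\FF$ in which $t$ has least positive value. Every model $L$ of $\mathbf{T}$ contains the henselization $K$ of $\FF(t)$. This field is large, it satisfies $[K:K^p]=p$, and it is existentially closed in $\FF((t))$ by~\cite[Thm.~5.12]{k16}.

The valuation of $L$ with valuation ring $\OO_L[1/t]$ is trivial on $K$. Its residue field is discretely valued with uniformizer $t$ and residue field $\FF$, so it embeds over $K$ in $\FF((t))$. By Thm.~\ref{main}, the field $K$ is existentially closed in $L$.

In all models of $\mathbf{T}$, the valuation ring is defined by the formula $\exists z\,(z^2+z=tx^2)$, and $x$ lies outside it if and only if $tx$ has an inverse inside it. Hence all models of $\mathbf{T}$ satisfy the same existential sentences in the language of valued fields. For every such sentence, either it or its negation is therefore provable from $\mathbf{T}$. Since $\mathbf{T}$ is recursively axiomatized, a search through all proofs decides which of the two holds in $\FF((t))$.
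\end{proof}

\end{document}
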